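\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}

\title{Ground state energy of a dilute gas of fermion pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the attractive Hubbard model on $\bZ^3$, at any coupling strong enough to bind two fermions. We prove that, in the thermodynamic limit, the ground state energy per site at pair density $\rho$ is $-E_b\rho+2\pi\fa\rho^2/m+O(\rho^{5/2})$. Here $E_b$ and $m$ are the binding energy and the effective mass of a pair, and $\fa>0$ is the exact scattering length of two pairs, defined by a four-fermion problem. The pairs therefore have the energy of a dilute repulsive Bose gas, although the Pauli principle is the only source of repulsion. The error in both the upper and the lower bound has the order of the Lee-Huang-Yang correction.
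\end{abstract}

\section{Introduction and Main Result}

The ground state energy of dilute gases of structureless bosons is by now well understood. For particles of mass $m$ and a repulsive potential with scattering length $\fa$, the energy per volume is $2\pi\fa\rho^2/m$ to leading order in the density $\rho$ \cite{Dy,LY}. The Lee-Huang-Yang correction \cite{LHY} has order $\rho^{5/2}$. Bounds with errors of this order were obtained in \cite{ESY,BFS} and, from above for hard spheres, in \cite{BCGOPS}. The coefficient was established in \cite{YY,FS1,FS2}, and the upper bound was recently extended to hard spheres and to general repulsive potentials in \cite{BBCOS1,BBCOS2}. For lattice bosons, the leading order is proved in \cite{MNW}. Dilute Fermi gases with repulsive interactions are treated in \cite{LSS,GHNS}, and the repulsive Hubbard model in \cite{G,SY}.

The bosons found in experiments are bound states of fermions. The simplest setting in which this matters is a gas of spin $1/2$ fermions whose attraction binds pairs, that is, the Bose side of the BCS-BEC crossover \cite{Le,NSR}. At low density $\rho$ of pairs, its energy is expected to be
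\begin{equation}\label{eq:pred}
e(\rho)=-E_b\,\rho+\frac{2\pi\fa}{m}\rho^2\Big[1+\frac{128}{15\sqrt\pi}(\rho\fa^3)^{1/2}+\dots\Big],
\end{equation}
where $E_b$, $m$ and $\fa$ now refer to pairs; see \cite{PSS,ABCG,LC}. The length $\fa$ has to be computed from the Schr\"odinger equation for four fermions. For zero-range forces, Petrov, Salomon and Shlyapnikov \cite{PSS} found it to be about $0.6$ times the scattering length of two fermions, while BCS theory gives the factor $2$. The rigorous derivations of an effective Bose gas in \cite{HS,BHS} start from the BCS or the Bogoliubov-Hartree-Fock functional. They are restricted to quasi-free states, and so they do not capture this coupling.

To our knowledge, the term of order $\rho^2$ in (\ref{eq:pred}) has not been derived from a many-fermion Hamiltonian. Here we derive it for the attractive Hubbard model, at every coupling above the binding threshold, with an error of the predicted order. We build on the idea of \cite{BCGOPS} that a Jastrow factor can be extended up to the healing length, because its tree diagrams cancel.

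Let $a_{x\sigma}$, $\sigma\in\{\up,\dn\}$, be fermionic annihilation operators, let $\Omega$ be the vacuum, and put $d_x=a_{x\dn}a_{x\up}$. The Hamiltonian is
\[
H=\sum_{x,y,\sigma}(-\Delta)_{xy}\,a^*_{x\sigma}a_{y\sigma}-U\sum_x d_x^*d_x ,
\]
where $-\Delta$ has the symbol $\varepsilon(k)=2\sum_{i=1}^3(1-\cos k_i)$. Let $E_L(N)$ be its lowest eigenvalue on the torus $(\bZ/L\bZ)^3$, with $N$ particles of each spin. We set $e(\rho)=\lim E_L(N)/L^3$, as $L\to\infty$ and $N/L^3\to\rho$.

Write $dk$ for the normalized measure on $[-\pi,\pi]^3$, and let $U_c^{-1}=\int dk/(2\varepsilon(k))$. For $U>U_c$, the relative Hamiltonian $-2\Delta-U\delta_0$ on $\ell^2(\bZ^3)$ has a normalized ground state $\varphi>0$, with eigenvalue $-E_b<0$. The binding energy and the effective mass are given by
\begin{equation}\label{eq:Eb}
U\int\frac{dk}{2\varepsilon(k)+E_b}=1,\qquad \frac1m=\sum_x\varphi(x)\varphi(x+e_1).
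\end{equation}

To define $\fa$, consider real, translation invariant wave functions on $\bZ^3$ with two particles of each spin. Their scalar product per site is $(\Phi,\Phi')=\frac12\la a_{0\up}\Phi,a_{0\up}\Phi'\ra$. We call such a function \emph{localized} if it decays rapidly, meaning faster than any power, in the diameter of the configuration. Two free pairs at rest are described by the bounded function
\[
\Phi_0=\tfrac12(B^*)^2\Omega,\qquad B^*=\sum_{x,y}\varphi(x-y)\,a^*_{x\up}a^*_{y\dn}.
\]
Since $(H+2E_b)\Phi_0$ is localized, we can set
\begin{equation}\label{eq:g}
\frac{2\pi\fa}{m}=g:=\inf\big\{(\Phi,(H+2E_b)\Phi)\;:\;\Phi-\Phi_0\text{ localized}\big\}.
\end{equation}
This is the usual variational definition of a scattering length. Lemma \ref{lm:scat} relates it to the zero-energy scattering solution.

\begin{theorem}\label{thm:main}
Let $U>U_c$. Then $\fa>0$, and there is a constant $C$, depending only on $U$, such that
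\[
\Big|\,e(\rho)+E_b\,\rho-\frac{2\pi\fa}{m}\rho^2\Big|\le C\rho^{5/2}
\]
for all sufficiently small $\rho>0$.
\end{theorem}

The uncorrelated BCS state corresponds to the choice $\Phi=\Phi_0$ in (\ref{eq:g}). This gives a strictly larger coefficient, because $g>0$ forces $(H+2E_b)\Phi_0\neq0$. The proof also shows that the pairs are coherent over distances $|x|\ll\rho^{-3/4}$; see (\ref{eq:coh}). We do not determine the coefficient of $\rho^{5/2}$, and we do not track $C$ as $U\downarrow U_c$.

\section{The Trial State}

We work directly on $\bZ^3$. A translation invariant state is represented by its GNS vector $\Psi$. It has density $\rho$ if $\|a_{0\sigma}\Psi\|^2=\rho$ for both spins. We use the standard fact that $e(\rho)$ is the minimal energy per site among these states. Indeed, weak limits of translation averaged ground states attain $e(\rho)$. Conversely, a given state can be restricted to a large cube, gauge averaged and repeated periodically, and the particle numbers can then be corrected at a bounded cost per particle.

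We write $\tau_x$ for translations and $\la x\ra=(1+|x|^2)^{1/2}$. For real $f$, we put $a_\sigma(f)=\sum_xf(x)a_{x\sigma}$. A \emph{polynomial} $O$ is a real linear combination of normally ordered monomials in the $a_{x\sigma},a^*_{x\sigma}$, of bounded degree and with summable coefficients. The $\ell^1$ norm of the coefficients is denoted by $\|O\|_1$; it dominates the operator norm. All polynomials below have a definite \emph{charge}, the number of creators minus the number of annihilators. Their degrees stay below a fixed number, so that $\|OO'\|_1\le C\|O\|_1\|O'\|_1$. A polynomial is \emph{local} if the coefficient of a monomial decays rapidly in the largest distance of its sites from the origin. Polynomials also act on bounded few-particle wave functions.

We first write $K=H+\frac{E_b}2\sum_{x,\sigma}a^*_{x\sigma}a_{x\sigma}$ as a sum of squares. Let $T=-\Delta+E_b/2$. For $\alpha=(s,j)\in(0,\infty)\times\{1,2,3,4\}$ and $\gamma=e^{-sT}\delta_x$, define
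\begin{align*}
A_{x,(s,1)}&=\sqrt2\,a_\up(T\gamma)-\tfrac U{\sqrt2}\,a^*_\dn(\gamma)d_x, &
A_{x,(s,3)}&=\tfrac U{\sqrt2}\,a_\up(\gamma)d_x,\\
A_{x,(s,2)}&=\sqrt2\,a_\dn(T\gamma)+\tfrac U{\sqrt2}\,a^*_\up(\gamma)d_x, &
A_{x,(s,4)}&=\tfrac U{\sqrt2}\,a_\dn(\gamma)d_x .
\end{align*}
We write $\int d\alpha=\sum_j\int_0^\infty ds$. The $A_{0,\alpha}$ are local, with bounds that decay exponentially in $s$. All estimates on $\alpha$-dependent quantities derived from them inherit this decay, and we do not display it.

\begin{lemma}\label{lm:sos}
Let $h_x=\int A^*_{x,\alpha}A_{x,\alpha}\,d\alpha$. Then $K=\sum_xh_x$, and a translation invariant state of density $\rho$ has energy per site $\la\Psi,h_0\Psi\ra-E_b\rho$. Moreover, $A_{x,\alpha}B^*\Omega=0$.
\end{lemma}

\begin{proof}
By the anticommutation relations,
\[
\sum_jA^*_{x,(s,j)}A_{x,(s,j)}=2\sum_\sigma a^*_\sigma(T\gamma)a_\sigma(T\gamma)+U\Big(\partial_s\big[a^*_\up(\gamma)a^*_\dn(\gamma)\big]d_x+\text{h.c.}\Big)+U^2\|\gamma\|_2^2\,d_x^*d_x .
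\]
Integrated over $s$, the second term gives $-2Ud_x^*d_x$. The third gives $Ud_x^*d_x$, by (\ref{eq:Eb}). The first, summed also over $x$, is the second quantization of $2\int_0^\infty T^2e^{-2sT}ds=T$. The last claim follows from $2T\varphi=U\varphi(0)\delta_0$.
\end{proof}

The resulting stability bound $K\ge0$ is only a tool here, and we claim no priority for it.

Next we introduce pair operators. On two particles of opposite spin with momenta $p/2\pm q$, where $p\in[-\pi,\pi]^3$, the operator $K$ acts as
\[
K_p=12+E_b-4\sum_i\cos(p_i/2)\cos q_i-U|1\ra\la1|=K_0+4\sum_i(1-\cos(p_i/2))\cos q_i .
\]
The kinetic symbol exceeds its minimum by at most $2\varepsilon(q)$, and the interaction has rank one. Hence $K_p$ has exactly one eigenvalue $\nu(p)$ below its essential spectrum, at distance at least $E_b$ from it. The eigenfunction is nonnegative in position space, so its expectation of $\cos q_i$ is nonnegative. If $\nu(p)=0$, it must therefore equal $\varphi$, and then $p=0$. First order perturbation theory gives $\nu(p)=|p|^2/(2m)+O(|p|^4)$. Thus $\nu\ge\varepsilon/C$. We also write $\nu$ for the convolution operator with this symbol, and $\check\nu$ for its kernel.

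As a function of the two momenta $k,k'$, the eigenfunction, normalized in each fiber, is proportional to $(T(k)+T(k')-\nu(k+k'))^{-1}$. It is even, periodic and analytic. Let $\beta(u,v)$ be its inverse Fourier transform, and put
\[
b_x^*=\sum_{u,v}\beta(u-x,v-x)\,a^*_{u\up}a^*_{v\dn},\qquad b(f)=\sum_xf(x)b_x .
\]
Then $b_0$ is local and inversion symmetric, the vectors $b_x^*\Omega$ are orthonormal, $\sum_xb_x^*=B^*$, and $Kb^*(f)\Omega=b^*(\nu f)\Omega$. The $b_x$ commute with each other. By locality, with $b^\#$ denoting $b$ or $b^*$,
\begin{equation}\label{eq:comm}
\|[b^\#(f),O]\|_1\le C\|f\|_\infty\|O\|_1,\qquad \|[b(f),b^*(f')]\|_1\le C\|f\|_2\|f'\|_2 .
\end{equation}
The constant term of the last commutator is $\la f,f'\ra$. It follows from (\ref{eq:comm}) that
\begin{equation}\label{eq:bstar}
\|b^*(f)\psi\|\le\|b(f)\psi\|+C\|f\|_2\|\psi\| .
\end{equation}

The energy controls the left ideal generated by the $A_{x,\alpha}$. Let $\cI$ consist of the polynomials $J$ with a representation
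\begin{equation}\label{eq:ideal}
J=\sum_y\int O_{y,\alpha}A_{y,\alpha}\,d\alpha,\qquad [J]:=\sum_y\la y\ra^5\Big(\int\|O_{y,\alpha}\|_1^2\,d\alpha\Big)^{1/2}<\infty .
\end{equation}
We regard the representation as part of $J$. Then $[OJ]\le C\|O\|_1[J]$ and $[\tau_xJ]\le C\la x\ra^5[J]$. In a translation invariant state,
\begin{equation}\label{eq:Jbd}
\|\tau_x(J)\Psi\|\le[J]\,\la\Psi,h_0\Psi\ra^{1/2}.
\end{equation}

\begin{lemma}\label{lm:ideal}
The operators
\[
b_u-b_0,\qquad a_{0\up}-a^*_\dn(\varphi)\,b_0,\qquad a_{u\dn}a_{0\up}-\varphi(u)\,b_0,
\]
and all products of three annihilation operators, belong to $\cI$. Their norms $[\,\cdot\,]$ grow at most polynomially in the sites involved.
\end{lemma}

To describe the scattering of two pairs we put, for even $f:\bZ^3\to\mathbb R$,
\[
If=\tfrac12\sum_{x,y}f(x-y)\,b_x^*b_y^*\,\Omega .
\]
Thus $\Phi_0=I1$. The adjoint with respect to $(\cdot,\cdot)$ is $(I^*\Phi)(y)=\frac12\la\Omega,b_yb_0\Phi\ra$. Commuting operators towards the vacuum, we find
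\begin{equation}\label{eq:KI}
KI=2I\nu+R,\qquad 2I^*I=1+R_1,\qquad I^*KI=\nu+R_2 .
\end{equation}
The remainders come from overlapping pairs. For instance, $Rf=\frac12\sum f(x-y)[[K,b_x^*],b_y^*]\Omega$. The kernels of $R,R_1,R_2$ decay rapidly in all relative coordinates, and $R_2$ is symmetric.

\begin{lemma}\label{lm:scat}
We have $g>0$. There are a localized $\eta$ and an even, rapidly decaying $v$ with $\sum_xv(x)=g$, such that
\[
K\big(I(1-\omega_\infty)+\eta\big)=0,\qquad\text{where }\ \widehat\omega_\infty=\widehat v/\nu .
\]
\end{lemma}

In particular $\omega_\infty(x)\simeq\fa/|x|$ at infinity. We cut off this tail at a length $\ell\gg1$. Fix an even $\zeta\in C_c^\infty(\mathbb R^3)$ equal to $1$ on the unit ball, and set
\[
\widehat w(p)=\zeta(\ell p)\,\widehat\omega_\infty(p),\qquad\omega=\omega_\infty-w,\qquad W=\nu w,\qquad\Phi_\ell=I(1-\omega)+\eta .
\]
Then
\begin{equation}\label{eq:tree}
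\sum_x\omega(x)=0,\qquad\sum_xW(x)=g,\qquad\|w\|_\infty\le C/\ell,\qquad K\Phi_\ell=2IW+Rw .
\end{equation}
The derivatives of $\widehat\omega$ of order $n$ are bounded by $C_n|p|^{-2-n}$ and vanish for $|p|<1/\ell$. A dyadic decomposition in $p$ gives, for every $n$ and every unit vector $e\in\bZ^3$,
\begin{equation}\label{eq:om}
\la x\ra|\omega(x)|+\la x\ra^2|\omega(x+e)-\omega(x)|+\ell^3|W(x)|\le C_n\la x/\ell\ra^{-n}.
\end{equation}
Hence $\|\omega\|_1\le C\ell^2$ and $\|\omega\|_2^2\le C\ell$. We write $\omega_x=\omega(\cdot-x)$. Since $2I^*\Phi_\ell-(1-\omega)$ decays rapidly, uniformly in $\ell$, we also have
\begin{equation}\label{eq:Ql}
(\Phi_\ell,K\Phi_\ell)=\la1-\omega,W\ra+O(1/\ell)=g+O(1/\ell).
\end{equation}

We can now define the trial state. Write $\eta=\sum_x\tau_x(q^*)\Omega$, with $q^*$ a local polynomial in the creation operators. For $z>0$, let
\begin{equation}\label{eq:S}
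S=z\sum_xb_x^*-\frac{z^2}2\sum_{x,y}\omega(x-y)\,b_x^*b_y^*+z^2\sum_x\tau_x(q^*).
\end{equation}
Formally, $e^S\Omega=\Omega+zB^*\Omega+z^2\Phi_\ell+\dots$. To give this a meaning, we periodize $S$ on a torus, normalize $e^S\Omega$, and take a weak limit point as $L\to\infty$. The result is a translation invariant state $\Psi_z$. We only use the relation
\begin{equation}\label{eq:SD}
a_{x\sigma}\Psi_z=[a_{x\sigma},S]\,\Psi_z .
\end{equation}
It holds on each torus, and it passes to the limit because $[a_{x\sigma},S]$ has summable coefficients.

The theorem follows from the next two propositions. They are proved in Sections \ref{sec:up} and \ref{sec:low}, after the two lemmas.

\begin{prop}\label{prop:up}
Let $\ell=c/z$, with $c>0$ a small enough constant. Then, for all small $z>0$,
\[
\|a_{0\sigma}\Psi_z\|^2=z^2+O(z^3),\qquad\la\Psi_z,h_0\Psi_z\ra=gz^4+O(z^5).
\]
\end{prop}

\begin{prop}\label{prop:low}
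There is $C>0$ such that, for all small $\rho>0$, every translation invariant state $\Psi$ of density $\rho$ with $\la\Psi,h_0\Psi\ra\le2g\rho^2$ satisfies
\[
\la\Psi,h_0\Psi\ra\ge g\rho^2-C\rho^{5/2}+\frac\rho C\max_{|x|\le\rho^{-1/2}}\|(b_x-b_0)\Psi\|^2 .
\]
\end{prop}

The two spin densities of $\Psi_z$ are equal. By Prop.~\ref{prop:up}, they are at least $\rho$ if $z^2=\rho+C\rho^{3/2}$ with $C$ large. Mixing with the vacuum brings the density to $\rho$ and does not increase $\la h_0\ra$. Hence $e(\rho)+E_b\rho\le g\rho^2+C\rho^{5/2}$. Prop.~\ref{prop:low} then applies to a minimizing state and gives the lower bound. This proves Theorem \ref{thm:main}.

For a minimizing state, the two bounds also give $\|(b_x-b_0)\Psi\|^2\le C\rho^{3/2}(1+\rho|x|^2)$ for all $x$. By Lemma \ref{lm:ideal} and (\ref{eq:Jbd}), we have $\|b_0\Psi\|\ge\rho^{1/2}-C\rho$ and $\|(d_0-\varphi(0)b_0)\Psi\|\le C\rho$. Therefore
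\begin{equation}\label{eq:coh}
\re\la\Psi,d_0^*d_x\Psi\ra\ge\varphi(0)^2\rho\,\big[1-C\rho^{1/2}(1+\rho|x|^2)\big].
\end{equation}

Let us explain the mechanism. The quadratic term in (\ref{eq:S}) plays the role of a Jastrow factor for pairs. The cutoff costs a relative error $1/\ell$, so $\ell$ must be of order $\rho^{-1/2}$. On this scale, each line of a tree diagram has weight $\rho\|\omega\|_1\lesssim c^2$, which does not tend to zero with $\rho$. A loop, such as $\rho\|\omega\|_2^2$, has order $\rho^{1/2}$. The choice of $\ell$, and the observation that the trees cancel, come from \cite{BCGOPS}, where numerator and denominator are expanded at fixed particle number. Here the cancellation is enforced by $\sum\omega=0$, which annihilates every leaf, and a self-consistent inequality replaces the expansion. The same device controls the lower bound, where the correlations of the trial state are used to complete the squares in $h_x$.

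For elementary bosons, exponentials of quadratic expressions were used in \cite{ESY}; in general, $e^S\Omega$ is a coupled cluster state \cite{CK}. Lower bounds by completing squares appear in \cite{BFS,FS1} and, for fermions, in \cite{CHN,GHNS}.

\section{Proof of Lemma \ref{lm:ideal} and Lemma \ref{lm:scat}}

\begin{proof}[Proof of Lemma \ref{lm:ideal}]
We write $\equiv$ for equality modulo $\cI$. Let $\mathcal G$ be the space of functions $G(t)=\int_0^1\phi(s)e^{-st}ds$, with real $\phi\in L^2$. They are entire, and they are dense in the continuous functions on the spectrum of $T$. With $G_x=G(T)\delta_x$, the definition of $\cI$ gives
\begin{equation}\label{eq:rel}
a_\up(TG_x)\equiv\tfrac U2a^*_\dn(G_x)d_x,\qquad a_\dn(TG_x)\equiv-\tfrac U2a^*_\up(G_x)d_x,\qquad a_\sigma(G_x)d_x\equiv0 .
\end{equation}

Fix neighbouring sites $x,y$, and define a signed measure $\mu$ by $\int G\,d\mu=\la\delta_x,G(T)\delta_y\ra$. It has no atoms, and $\int t^{-1}d\mu>0$. Choose $0\ne G\in\mathcal G$ with $\int G\,d\mu=0$. Then $G_y(x)=0$, so $d_x$ commutes with $a_\sigma^*(G_y)$. Multiplying (\ref{eq:rel}) at the site $y$ by $d_x$, we get
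\begin{equation}\label{eq:rel2}
a_\up(TG_y)d_x\equiv\tfrac U2a^*_\dn(G_y)d_xd_y,\qquad a_\dn(TG_y)d_x\equiv-\tfrac U2a^*_\up(G_y)d_xd_y .
\end{equation}
The zeros of $G$ are isolated, so $G\mu\neq0$, and there is $F\in\mathcal G$ with $\la F_x,G_y\ra=\int FG\,d\mu\ne0$. Multiply the first relation in (\ref{eq:rel2}) from the left by $a_\dn(F_x)$, and use $a_\dn(F_x)d_x\equiv0$ on both sides. This leaves $d_xd_y\equiv0$. Returning to (\ref{eq:rel2}), and exchanging $x$ and $y$, we obtain
\begin{equation}\label{eq:rel3}
a_\sigma(TG_y)d_x\equiv0\equiv a_\sigma(TG_x)d_y\qquad\text{for all $G\in\mathcal G$ with }\int G\,d\mu=0 .
\end{equation}

The measure $tG\mu$ is not a multiple of $\mu$. Indeed, $tG\mu=\lambda\mu$ implies $0=\lambda\int t^{-1}d\mu$, and then $G\mu=0$. So there is $G'\in\mathcal G$ with $\int G'd\mu=0$ and $\int tGG'd\mu=2/U$. We apply (\ref{eq:rel}) to the rightmost factor on each side of
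\[
a_\dn(TG'_x)\,a_\up(TG_y)=-a_\up(TG_y)\,a_\dn(TG'_x),
\]
then normal order and use (\ref{eq:rel3}). The left side becomes $d_y$ and the right side becomes $d_x$. Summing along paths, we conclude that $d_x\equiv d_y$ for all $x,y$. The Pauli principle now gives
\begin{equation}\label{eq:pauli}
a_{x\sigma}d_y=a_{x\sigma}(d_y-d_x)\equiv0 .
\end{equation}

Finally, take a strictly positive $G\in\mathcal G$. Then $\delta_0=\sum_y\lambda(y)\,TG_y$, where $\lambda=(TG(T))^{-1}\delta_0$ decays rapidly. From (\ref{eq:rel}) and $d_y\equiv d_0$,
\[
a_{0\up}\equiv\tfrac U2a_\dn^*(T^{-1}\delta_0)\,d_0=a^*_\dn(\varphi)\,d_0/\varphi(0),\qquad a_{0\dn}\equiv-a^*_\up(\varphi)\,d_0/\varphi(0).
\]
Multiplying by an annihilator and using (\ref{eq:pauli}), we get $a_{u\dn}a_{0\up}\equiv\varphi(u)d_0/\varphi(0)$ and $a_{u\sigma}a_{0\sigma}\equiv0$. By (\ref{eq:pauli}) again, every product of three annihilators is in $\cI$. Since $\sum\beta(u,v)\varphi(u-v)=\la b_0^*\Omega,B^*\Omega\ra=1$, we also get $b_0\equiv d_0/\varphi(0)$, and the remaining claims follow. The sites enter only through translations and sums along paths, so the norms grow polynomially.
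\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:scat}]
For bounded, translation invariant $\Phi$, let $\cQ(\Phi)=\int\|A_{0,\alpha}\Phi\|^2d\alpha$. If $\Phi$ is a localized function plus a multiple of $\Phi_0$, then $h_0\Phi$ decays rapidly, because $h_0B^*\Omega=0$. Translation invariance then gives $\cQ(\Phi)=(\Phi,K\Phi)$. As in (\ref{eq:Jbd}), we have $\|J\Phi\|\le[J]\cQ(\Phi)^{1/2}$. Taking for $J$ a product of four annihilators, we find, for every configuration $X$,
\begin{equation}\label{eq:pt}
|\Phi(X)|\le C\la\operatorname{diam}X\ra^C\,\cQ(\Phi)^{1/2}.
\end{equation}

We first show that $K+II^*\ge1/C$. Let $\psi$ be localized. By Lemma \ref{lm:ideal}, $a_{0\up}\psi=a_\dn^*(\varphi)b_0\psi+J\psi$ with $J\in\cI$. Hence $(\psi,\psi)\le\|b_0\psi\|^2+C\cQ(\psi)$. By translation invariance,
\[
\|b_0\psi\|^2=\sum_y\|b_ya_{0\up}\psi\|^2=\sum_y\big\|a^*_\dn(\varphi)b_yb_0\psi+[b_y,a^*_\dn(\varphi)]b_0\psi+b_yJ\psi\big\|^2 .
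\]
The first term contributes at most $C\|I^*\psi\|_2^2$. The operator in the second is cubic in the annihilators, so it lies in $\cI$, with a norm that decays rapidly in $y$. For the third, we use $\sum_yb_y^*b_y\le3$ on three-particle vectors. The last two terms thus contribute at most $C\cQ(\psi)$, which proves the claim.

Following Combes and Thomas \cite{CT}, we conjugate $K+II^*$ with $(r+\operatorname{diam}X)^n$, for $n\in\bZ$. This changes it by $O(1/r)$ in norm. Taking $r$ large, we see that $K+II^*$ is invertible on every polynomially weighted $\ell^2$ space. Consequently:
\begin{equation}\label{eq:reg}
\text{if $\psi$ is polynomially bounded and $(K+II^*)\psi$ is localized, then $\psi$ is localized.}
\end{equation}

Now let $\Phi_0+\eta_n$ be a minimizing sequence in (\ref{eq:g}). By the parallelogram law, $\eta_n$ is a Cauchy sequence for $\cQ$. By (\ref{eq:pt}), it converges pointwise, with a uniform polynomial bound, to some $\eta_\infty$. Put $\Phi=\Phi_0+\eta_\infty$. Minimality gives $(\Phi_0+\eta_n,K\psi)\to0$, uniformly over localized $\psi$ with $\cQ(\psi)\le C$. Taking first a fixed $\psi$, and then $\psi=\eta_n$, we get
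\begin{equation}\label{eq:EL}
K\Phi=0,\qquad g=(\Phi,K\Phi_0).
\end{equation}

Let $f_n=-2I^*\eta_n$. By (\ref{eq:KI}), we have $\nu f_n=-I^*K\eta_n+R^*\eta_n$. Hence
\[
\la f_n,\nu f_n\ra\le\cQ(If_n)^{1/2}\cQ(\eta_n)^{1/2}+C\le C\la f_n,\nu f_n\ra^{1/2}+C .
\]
By the discrete Sobolev inequality, the limit $\omega_\infty=-2I^*\eta_\infty$ lies in $\ell^6$. Moreover, $v:=\nu\omega_\infty=I^*K\Phi_0+R^*\eta_\infty$ decays rapidly. The distribution $\widehat\omega_\infty-\widehat v/\nu$ is supported at $0$, and its inverse transform vanishes at infinity. Thus $\widehat\omega_\infty=\widehat v/\nu$.

Set $\eta=\eta_\infty+I\omega_\infty$, so that $\Phi=I(1-\omega_\infty)+\eta$. Then $I^*\eta=\frac12R_1\omega_\infty$ decays rapidly, and $K\eta=-K\Phi_0+2Iv+R\omega_\infty$ is localized. By (\ref{eq:reg}), $\eta$ is localized. From (\ref{eq:EL}) and the symmetry of $R_2$,
\begin{align*}
g&=(\Phi,K\Phi_0)-(\Phi_0,K\Phi)=(I1,KI\omega_\infty)-(I\omega_\infty,KI1)\\
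&=\la1,v+R_2\omega_\infty\ra-\la\omega_\infty,R_21\ra=\sum_xv(x).
\end{align*}
If $g$ were zero, (\ref{eq:pt}) applied to $\Phi_0+\eta_n$ would give $\Phi=0$. This is impossible, since $2I^*\Phi\to1$ at infinity.
\end{proof}

\section{Proof of Proposition \ref{prop:up}}\label{sec:up}

We begin with two facts that are also needed for the lower bound. If $O$ is local and $O\Omega=0$, then
$Ob_x^*b_y^*\Omega=b_y^*Ob_x^*\Omega+b_x^*Ob_y^*\Omega+[[O,b_x^*],b_y^*]\Omega$. Therefore
\begin{equation}\label{eq:OPhi}
O\Phi_\ell=\sum_xb^*(1-\omega_x)\,Ob_x^*\Omega+O'\Omega,
\end{equation}
where $O'$ is local, uniformly in $\ell$. Let $P_{x,\alpha}$ be the polynomial in the creation operators with $P_{x,\alpha}\Omega=A_{x,\alpha}\Phi_\ell$. Since $\sum_xA_{0,\alpha}b_x^*\Omega=0$, we obtain from (\ref{eq:OPhi}) and (\ref{eq:Ql}) that
\begin{equation}\label{eq:P}
P_{0,\alpha}=O'_\alpha+\sum_xO'_{\alpha,x}\,b^*(\omega-\omega_x),\qquad\int\|P_{0,\alpha}\Omega\|^2d\alpha=g+O(1/\ell).
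\end{equation}
Here $O'_\alpha$ is local, uniformly in $\ell$. The $O'_{\alpha,x}$ are linear in the creators, local, and rapidly decaying in $x$.

We call $f=\omega_x-\omega_y$ a \emph{gradient} if $x,y$ are neighbours. By (\ref{eq:om}), gradients satisfy $\|f\|_2\le C$ and $\|f\|_1\le C\ell$, and they have sum zero. Let $\cP$ be the class of operators of definite charge of the form
\[
P=O+\sum_iO_i\,b^*(f_i),\qquad|P|:=\|O\|_1+\sum_i\|O_i\|_1<\infty,
\]
with gradients $f_i$. By (\ref{eq:comm}), multiplication by a polynomial $O$, from either side, preserves $\cP$ and increases $|P|$ by a factor of at most $C\|O\|_1$. Also, $\|P\Omega\|\le C|P|$. By (\ref{eq:P}), we have $\int|P_{x,\alpha}|^2d\alpha\le C$.

\begin{lemma}\label{lm:wick}
Assume that $\|a_{x\sigma}\xi\|\le\theta$ for all $x,\sigma$, and that $\|b(f)\xi\|\le\theta$ for all gradients $f$. If $P,P'\in\cP$ and the polynomial $O$ all have the same charge, then
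\begin{align}
\big|\la P\xi,P'\xi\ra-\la P\Omega,P'\Omega\ra\|\xi\|^2\big|&\le C|P||P'|\,\theta^2,\label{eq:w1}\\
\big\|P^*O\xi-\la P\Omega,O\Omega\ra\xi\big\|&\le C|P|\|O\|_1\,\theta .\label{eq:w2}
\end{align}
\end{lemma}

\begin{proof}
By (\ref{eq:comm}), we can write $P^*P'$ as a combination of terms $b^*(f')^{i}\,\mathsf m\,b(f)^{j}$, where $i,j\in\{0,1\}$ and $\mathsf m$ is a normally ordered monomial. The coefficients have $\ell^1$ norm at most $C|P||P'|$. The constant term is the vacuum expectation. Every other term has charge zero. It therefore begins with $b^*(f')$ or a creator, and ends with $b(f)$ or an annihilator. The factors in between have norm at most one, which gives (\ref{eq:w1}). In $P^*O$ only terms with $i=0$ occur, which gives (\ref{eq:w2}).
\end{proof}

We turn to the proposition, and write $\Psi=\Psi_z$. Let $O$ be one of $a_{0\up}$, $b_0$, $A_{0,\alpha}$. Its monomials contain between one and three annihilators. We eliminate them with (\ref{eq:SD}), letting them act as derivatives on polynomials in the creators. This gives $O\Psi=\widetilde O\Psi$, where $\widetilde O$ contains only creators. Each of its terms contains a product of one, two or three derivatives of $S$. A derivative of $S$, of any positive order, has the form
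\[
zO_1+z^2O_2+z^2\sum_xO_x\,b^*(\omega_x).
\]
Here $\|O_1\|_1,\|O_2\|_1\le C$, and $\|O_x\|_1$ decays rapidly in the distance from $x$ to the differentiated sites. Hence $\widetilde O$ is a combination of terms
\begin{equation}\label{eq:terms}
z^j\,\mathsf m\prod_{i=1}^k z^2b^*(\omega_{x_i}),\qquad 0\le k\le3,\quad j+2k\ge1,
\end{equation}
where $\mathsf m$ is a monomial in the creators. The coefficients are summable and decay rapidly in the $x_i$, uniformly in $\ell$.

At fixed $\ell$, we have $\widetilde O\Omega=e^{-S}Oe^S\Omega$ as power series in $z$. So the coefficient of $z$ in $\widetilde O\Omega$ is $OB^*\Omega$. If it vanishes, the coefficient of $z^2$ is $O\Phi_\ell$. The lowest order terms of $\widetilde O$ are therefore
\begin{equation}\label{eq:lead}
z\,a^*_\dn(\varphi)\ \text{ for }a_{0\up},\qquad z\ \text{ for }b_0,\qquad z^2P_{0,\alpha}\ \text{ for }A_{0,\alpha}.
\end{equation}

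In operator norm we only have the tree bound $\|z^2b^*(\omega_x)\|\le Cz^2\ell^2=Cc^2$. On $\Psi$, these factors are much smaller. Consider the finite numbers
\[
M_1=\|b^*(\omega)\Psi\|,\qquad M_2=\sup_{x,y}\|b^*(\omega_x)b^*(\omega_y)\Psi\| .
\]
Because $\sum\omega=0$, the leading term $z$ of $\widetilde b_u$ drops out of
\begin{equation}\label{eq:cancel}
b(\omega_x)\Psi=\sum_u\omega_x(u)\,(\widetilde b_u-z)\Psi .
\end{equation}
Each term (\ref{eq:terms}) of $\widetilde b_u-z$ has $j\ge2$ or $k\ge1$. We estimate all factors $z^2b^*(\omega_{x_i})$ but one in norm. This gives
\begin{equation}\label{eq:bz}
\|(\widetilde b_u-z)\Psi\|\le Cz^2(1+M_1),\qquad\|(\widetilde b_u-z)b^*(\omega_y)\Psi\|\le Cz^2(M_1+M_2).
\end{equation}
We combine (\ref{eq:cancel}) and (\ref{eq:bz}) with (\ref{eq:comm}) and (\ref{eq:bstar}). Since $\widetilde b_u$ commutes with $b^*(\omega_y)$, we find
\[
M_1\le Cc^2(1+M_1)+C\ell^{1/2},\qquad M_2\le Cc^2(M_1+M_2)+C\ell+C\ell^{1/2}M_1,
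\]
with $C$ independent of $c\le1$. Fixing $c$ small, we conclude that
\begin{equation}\label{eq:M}
M_1\le C\ell^{1/2},\qquad M_2\le C\ell,\qquad\|b(\omega_x)\Psi\|\le C\ell^{1/2}.
\end{equation}
It follows from (\ref{eq:SD}) that $\|a_{x\sigma}\Psi\|\le Cz$. For a gradient $f$, (\ref{eq:bz}) gives $\|b(f)\Psi\|\le\|f\|_1\|(b_0-z)\Psi\|\le Cz^{1/2}$. Thus Lemma \ref{lm:wick} applies to $\Psi$ with $\theta=Cz^{1/2}$.

Now let $O=a_{0\up}$ or $O=A_{0,\alpha}$. Write its leading term in (\ref{eq:lead}) as $z^nP$, with $n=1$ or $n=2$. By (\ref{eq:M}), the terms (\ref{eq:terms}) with $k\ge2$ are $O(z^3)$ on $\Psi$. Those with $k=1$ are $O(z^{j+3/2})$. Hence
\begin{equation}\label{eq:exp}
O\Psi=z^n\Big(P\Psi+z\sum_xO_x\,b^*(\omega_x)\Psi+\psi\Big),\qquad\|\psi\|\le Cz .
\end{equation}
The $O_x$ contain only creators and have the same charge as $P$, and $\|O_x\|_1$ decays rapidly. The middle term in the bracket has squared norm at most $Cz^2\ell\le Cz$. By (\ref{eq:w1}), we have $\|P\Psi\|^2=\|P\Omega\|^2+O(z)$. It remains to estimate the cross term
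\[
\la P\Psi,O_xb^*(\omega_x)\Psi\ra=\la b(\omega_x)\Psi,P^*O_x\Psi\ra+\la[b(\omega_x),P]\Psi,O_x\Psi\ra .
\]

In the first term, the trees cancel once more: $\la b(\omega_x)\Psi,\Psi\ra=0$, by translation invariance and $\sum\omega=0$. By (\ref{eq:w2}) and (\ref{eq:M}), this term is thus bounded by $C\ell^{1/2}\theta\|O_x\|_1\le C\|O_x\|_1$.

For the second term, let $f=\omega_y-\omega_{y'}$ be a gradient. Then $\la\omega_y,f\ra=\frac12\|f\|_2^2$ and $\|\omega_x-\omega_y\|_2\le C|x-y|$. Consequently
\[
\|[b(\omega_x),b^*(f)]\Psi\|\le|\la\omega_x,f\ra|+C\ell^{1/2}z\le C\la x-y\ra .
\]
Together with (\ref{eq:comm}), (\ref{eq:P}) and $\|b^*(f)\Psi\|\le C$, this gives $\|[b(\omega_x),P]\Psi\|\le C\la x\ra$.

The sum of the cross terms over $x$ is therefore bounded, and (\ref{eq:exp}) yields
\[
\|O\Psi\|^2=z^{2n}\big(\|P\Omega\|^2+O(z)\big).
\]
For $O=a_{0\up}$, this is the first claim. For $O=A_{0,\alpha}$, we integrate over $\alpha$ and use (\ref{eq:P}) to get the second. \qed

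\section{Proof of Proposition \ref{prop:low}}\label{sec:low}

Let $\ell=c\rho^{-1/2}$. The constants $C$ do not depend on $c\le1$ until we fix it at the end. By (\ref{eq:Jbd}) and the assumption on the energy,
\begin{equation}\label{eq:ap}
\|\tau_x(J)\Psi\|\le C[J]\,\rho\qquad\text{for all }J\in\cI .
\end{equation}
We set
\[
\delta=\ell^{-3/2}+\max_{|x|\le\ell}\|(b_x-b_0)\Psi\|,\qquad\theta=\ell\delta .
\]
Summing (\ref{eq:ap}) along a path gives $\delta\le\ell^{-3/2}+C\ell\rho$. We will use repeatedly that
\begin{equation}\label{eq:sizes}
\rho^{1/2}\le\theta\le C,\qquad\rho^{3/2}\le\rho/\ell\le\ell^{-3}\le\delta^2,\qquad\rho\theta^2=c^2\delta^2 .
\end{equation}
Let $\chi$ be the multiple of $\la x/\ell\ra^{-10}$ with $\sum_x\chi(x)=1$. As a function on $\mathbb R^3$, it satisfies
\begin{equation}\label{eq:chi}
\chi(x+y)\le C\la y/\ell\ra^{10}\chi(x),\qquad\ell|\nabla\chi|+\ell^2|\nabla^2\chi|\le C\chi .
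\end{equation}

For a vector $\xi$ with $\|\xi\|\le1$, to be chosen below, we put
\[
\cX=\sum_x\chi(x)\int\|A_{x,\alpha}\Psi-\rho P_{x,\alpha}\xi\|^2d\alpha,\qquad\mathcal M=\sum_x\chi(x)\int P^*_{x,\alpha}A_{x,\alpha}\,d\alpha .
\]
Expanding the square, we have
\begin{equation}\label{eq:square}
\la\Psi,h_0\Psi\ra=\cX+2\rho\re\la\xi,\mathcal M\Psi\ra-\rho^2\sum_x\chi(x)\int\|P_{x,\alpha}\xi\|^2d\alpha .
\end{equation}
The scattering equation allows us to identify the main part of $\mathcal M$.

\begin{lemma}\label{lm:M}
We have $\mathcal M=\sum_{x,y}\kappa(x,y)\,b_xb_y+\cE_1+\cE_2$, where $\kappa$ is real and symmetric, and
\begin{equation}\label{eq:kappa}
\sum_{x,y}\kappa(x,y)=g,\qquad|\kappa(x,y)|\le\frac{C_n\,\chi(x)}{\ell^2\la x-y\ra}\,\la(x-y)/\ell\ra^{-n}\quad\text{for all }n .
\end{equation}
The remainders have the form
\[
\cE_1=\frac1\ell\sum_x\chi(x)\sum_i\tau_x(P_i^*J_i),\qquad\cE_2=\sum_x\chi(x)\sum_i\tau_x(P_i^*J_i),
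\]
each with its own family of $P_i\in\cP$ and $J_i\in\cI$ satisfying $\sum_i|P_i|[J_i]\le C$. The sums over $i$ may include integrals over $\alpha$. In $\cE_1$, the family may depend on $x$. In $\cE_2$ it does not, $P_i\Omega=0$, and $P_i^*J_i$ has charge $-4$.
\end{lemma}

\begin{proof}
We normal order $\int P_{0,\alpha}^*A_{0,\alpha}d\alpha$. Terms containing a creator arise only for $j=1,2$, and they are multiples of $a_\sigma^*(\gamma)P^*_{0,\alpha}d_0$. We insert (\ref{eq:P}). This gives terms $P_i^*J_i$, in which $P_i$ is $a_\sigma(\gamma)$ or $b^*(\omega-\omega_x)a_\sigma(\gamma)$, and $J_i$ is a local polynomial of degree at least three in the annihilators. By Lemma \ref{lm:ideal}, these terms form $\cE_2$.

The rest is the quartic polynomial $M$ in the annihilators with $M^*\Omega=h_0\Phi_\ell$. Define quadratic polynomials $r_x$ in the annihilators by $r_x^*\Omega=h_0b_x^*\Omega-\check\nu(x)b_0^*\Omega$. From $h_0B^*\Omega=0$, $\nu(0)=0$ and $Kb^*(f)\Omega=b^*(\nu f)\Omega$, we get
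\begin{equation}\label{eq:marg}
\sum_xr_x=0,\qquad\sum_t\tau_t(r_{x-t})=0 .
\end{equation}
By (\ref{eq:OPhi}) and $\nu\omega=v-W$,
\begin{equation}\label{eq:Mdec}
M=b_0\,b(W)-\sum_xr_x\,b(\omega_x)+Q,
\end{equation}
where $Q$ is quartic in the annihilators and local, uniformly in $\ell$. After averaging with $\chi$, the first term contributes the symmetrization of $\chi(x)W(y-x)$ to $\kappa$. This kernel satisfies (\ref{eq:kappa}), by (\ref{eq:tree}) and (\ref{eq:om}).

To treat $Q$, we sum (\ref{eq:Mdec}) over all translations, and compare with (\ref{eq:tree}) and (\ref{eq:marg}). This shows that $\sum_x\tau_x(Q^*)\Omega=Rw$, which is localized with bounds of order $1/\ell$. In $\sum_x\chi(x)\tau_x(Q)$, we replace the weight $\chi(x)$ of each monomial by the value of $\chi$ at the lexicographically first site of that monomial. By (\ref{eq:chi}) and Lemma \ref{lm:ideal}, the error has the form $\cE_1$, with $P_i=1$. After the replacement, the coefficients are values of $\chi$ times values of $Rw$. So what remains also has the form $\cE_1$.

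Finally, we average the sum in (\ref{eq:Mdec}) and label each monomial of $r_x$ by the site of its spin-up operator. This gives
\begin{equation}\label{eq:F}
\sum_{y,u}a_{y+u,\dn}\,a_{y\up}\sum_{t,x}F_u(t,x)\,\chi(y+t)\,b(\omega_{y+x}),
\end{equation}
where $F_u(t,x)$ is independent of $\ell$ and decays rapidly in $u,t,x$. By (\ref{eq:marg}), both $\sum_tF_u$ and $\sum_xF_u$ vanish. We may thus replace $\chi(y+t)$ by $\chi(y+t)-\chi(y)$, and $\omega_{y+x}$ by $\omega_{y+x}-\omega_y$. By Lemma \ref{lm:ideal}, replacing $a_{y+u,\dn}a_{y\up}$ by $\varphi(u)b_y$ then produces an error of the form $\cE_1$. We are left with $\sum\kappa_1(y,y')b_yb_{y'}$, where
\[
\kappa_1(y,y')=\sum_{t,x}F(t,x)\big(\chi(y+t)-\chi(y)\big)\,\omega(y'-y-x),\qquad F=\sum_u\varphi(u)F_u .
\]
This kernel has sum zero, since $\sum\omega=0$.

We expand $\chi$ to first order around $y$. The Taylor remainder obeys the bound in (\ref{eq:kappa}). The linear term is $\nabla\chi(y)\cdot(F_1*\omega)(y'-y)$, with $F_1(x)=\sum_tt\,F(t,x)$. Inversion symmetry gives $F(-t,-x)=F(t,x)$, so $F_1$ is odd. Hence $F_1*\omega$ is odd and, by (\ref{eq:om}), bounded by $C_n\la x\ra^{-2}\la x/\ell\ra^{-n}$. Symmetrizing in $y,y'$ turns the linear term into
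\[
\tfrac12\big(\nabla\chi(y)-\nabla\chi(y')\big)\cdot(F_1*\omega)(y'-y),
\]
which also obeys the bound in (\ref{eq:kappa}).
\end{proof}

We now choose $\xi$. Let $\bar\chi(x)=g^{-1}\sum_y\kappa(x,y)$ and $\bar b=b(\bar\chi)$. Then $|\bar\chi|\le C\chi$, $\sum\bar\chi=1$, and
\begin{equation}\label{eq:split}
\sum_{x,y}\kappa(x,y)\,b_xb_y=g\,\bar b^2+\sum_{x,y}\kappa(x,y)(b_x-\bar b)(b_y-\bar b).
\end{equation}
The vector $\xi$ is obtained from $\Psi$ by removing two pairs from the mode $\bar\chi$. Put $D=\ell^{3/2}\bar b$ and $n=D^*D$. By (\ref{eq:comm}), there is $C_0\ge1$ with $\|[D,D^*]\|\le2C_0$. Hence
\[
\Gamma:=(D^*)^2D^2+C_0^2\ge n^2-2C_0n+C_0^2=(n-C_0)^2 .
\]
The square root is operator monotone, so $\Gamma^{1/2}\ge n-C_0$. We define
\[
\xi=Z\Psi,\qquad Z=D^2\,\Gamma^{-1/2}.
\]
Then $\|Z\|\le1$, and $Z^*D^2=\Gamma^{1/2}-C_0^2\Gamma^{-1/2}\ge n-2C_0$. Thus
\begin{equation}\label{eq:main}
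\la\xi,\bar b^2\Psi\ra\ge\|\bar b\Psi\|^2-C\ell^{-3}.
\end{equation}

The operator $Z$ almost commutes with each $a=a_{x\sigma}$. Indeed, $[D,a]=0$, while $[D^*,a]$ commutes with $D^*$ and has norm at most $C\ell^{-3/2}$. Therefore
\[
[Z,a]=-\frac2\pi\int_0^\infty D^2(\Gamma+t)^{-1}D^*\,[D^*,a]\,D^2(\Gamma+t)^{-1}\,\frac{dt}{\sqrt t}.
\]
Since $n\le2\Gamma^{1/2}$, we have $\|D^2(\Gamma+t)^{-1}D^*\|\le C(1+t)^{-1/4}$. Also, $\|D^2(\Gamma+t)^{-1}\|\le(1+t)^{-1/2}$. It follows that $\|[Z,a]\|\le C\ell^{-3/2}$. By the Leibniz rule, the same bound holds for $[Z,b_x]$. We conclude that
\begin{equation}\label{eq:good}
\|a_{x\sigma}\xi\|\le C\theta,\qquad\|(b_x-b_y)\xi\|+\|(b_x-b_y)\Psi\|\le C\delta\,\la(x-y)/\ell\ra .
\end{equation}
A gradient $f=\omega_x-\omega_{x'}$ has sum zero, so $b(f)=\sum_yf(y)(b_y-b_x)$. By (\ref{eq:om}) and (\ref{eq:good}), we get $\|b(f)\xi\|\le C\theta$. Hence Lemma \ref{lm:wick} applies to $\xi$. With (\ref{eq:P}), it gives
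\begin{equation}\label{eq:third}
\int\|P_{x,\alpha}\xi\|^2d\alpha\le g+C/\ell+C\theta^2 .
\end{equation}

Next we estimate the two terms in (\ref{eq:split}). Lemma \ref{lm:ideal} and (\ref{eq:ap}) give $\rho^{1/2}=\|a_{0\up}\Psi\|\le\|b_0\Psi\|+C\rho$. With (\ref{eq:good}) and (\ref{eq:sizes}),
\begin{equation}\label{eq:cond}
\|\bar b\Psi\|^2=\|b_0\Psi\|^2-\frac12\sum_{x,y}\bar\chi(x)\bar\chi(y)\|(b_x-b_y)\Psi\|^2\ge\rho-C\delta^2 .
\end{equation}
For the second term, write $\sum_y\kappa(x,y)(b_y-\bar b)=\chi(x)\,b(f_x)$. Then $f_x$ has sum zero. By (\ref{eq:kappa}), it satisfies $\|f_x\|_2\le C\ell^{-3/2}$ and $\sum_y|f_x(y)|\la y/\ell\ra\le C\la x/\ell\ra$. So (\ref{eq:bstar}) and (\ref{eq:good}) give $\|b^*(f_x)\xi\|\le C\delta\la x/\ell\ra$, and
\begin{equation}\label{eq:fluct}
\Big|\sum_{x,y}\kappa(x,y)\la\xi,(b_x-\bar b)(b_y-\bar b)\Psi\ra\Big|\le\sum_x\chi(x)\,\|b^*(f_x)\xi\|\,\|(b_x-\bar b)\Psi\|\le C\delta^2 .
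\end{equation}

We turn to the remainders. By (\ref{eq:w1}), we have $\|P\xi\|\le C|P|$ for all $P\in\cP$. With (\ref{eq:ap}), this gives
\begin{equation}\label{eq:E1}
|\la\xi,\cE_1\Psi\ra|\le C\rho/\ell .
\end{equation}
For $\cE_2$ we need a refinement of (\ref{eq:ap}). Given $J$ as in (\ref{eq:ideal}), set $\widehat J=\sum_y\int O_{y,\alpha}P_{y,\alpha}\,d\alpha$. Then $\widehat J\in\cP$, $|\widehat J|\le C[J]$ and $\widehat J\Omega=J\Phi_\ell$. The charge of $\widehat J$ exceeds that of $J$ by four. By the Cauchy-Schwarz inequality and (\ref{eq:chi}),
\begin{equation}\label{eq:dress}
\sum_x\chi(x)\,\big\|\tau_{x+u}(J)\Psi-\rho\,\tau_{x+u}(\widehat J)\xi\big\|\le C[J]\,\cX^{1/2}\qquad\text{for }|u|\le\ell .
\end{equation}
In $\cE_2$, the operators $P_i$ and $\widehat J_i$ have the same charge, and $P_i\Omega=0$. So (\ref{eq:w1}) gives $\|\tau_x(P_i)\xi\|\le C|P_i|\theta$ and $|\la\tau_x(P_i)\xi,\tau_x(\widehat J_i)\xi\ra|\le C|P_i|[J_i]\theta^2$. Hence
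\begin{equation}\label{eq:E2}
|\la\xi,\cE_2\Psi\ra|\le C\theta\cX^{1/2}+C\rho\theta^2 .
\end{equation}

We insert Lemma \ref{lm:M}, (\ref{eq:split}), (\ref{eq:main}) and (\ref{eq:third})--(\ref{eq:E2}) into (\ref{eq:square}). Using (\ref{eq:sizes}) and $C\rho\theta\cX^{1/2}\le\cX/4+C\rho^2\theta^2$, we arrive at
\begin{equation}\label{eq:almost}
\la\Psi,h_0\Psi\ra\ge g\rho^2+\tfrac34\cX-C\rho\,\delta^2 .
\end{equation}

It remains to bound $\delta$ in terms of $\cX$. For $|y|\le\ell$, write $J=b_y-b_0$ as a sum of at most $2\ell$ terms $\tau_u(b_e-b_0)$, with $|e|=1$ and $|u|\le\ell$. The corresponding $\widehat J$ has $|\widehat J|\le C\ell$. By (\ref{eq:OPhi}) with $O=b_0$,
\[
\|\widehat J\Omega\|=\|(b_y-b_0)\Phi_\ell\|\le\|\omega_y-\omega\|_2+C\le C\ell^{1/2}.
\]
So (\ref{eq:w1}) gives $\|\tau_x(\widehat J)\xi\|\le C\ell^{1/2}+C\ell\theta$. We apply (\ref{eq:dress}) to each term of $J$. Since $\|\tau_x(J)\Psi\|$ does not depend on $x$, we obtain
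\[
\delta\le\ell^{-3/2}+C\ell\cX^{1/2}+C\rho\,(\ell^{1/2}+\ell\theta)\le C\ell^{-3/2}+C\ell\cX^{1/2}+Cc^2\delta .
\]
As in Section \ref{sec:up}, the last term is absorbed when $c$ is small. Thus
\begin{equation}\label{eq:delta}
\rho\,\delta^2\le Cc^2\cX+C\rho\,\ell^{-3}.
\end{equation}
We now fix $c$ so small that (\ref{eq:almost}) and (\ref{eq:delta}) give
\[
\la\Psi,h_0\Psi\ra\ge g\rho^2+\tfrac12\cX-C\rho^{5/2}.
\]
By (\ref{eq:delta}) again, $\cX\ge\rho\delta^2/C-C\rho^{5/2}$. By (\ref{eq:good}), $\|(b_x-b_0)\Psi\|\le C\delta$ for $|x|\le\rho^{-1/2}$. This proves Prop.~\ref{prop:low}. \qed

\end{document}
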